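\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bv}[1]{[\![#1]\!]}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\HEN}{\mathrm{HEN}}
\newcommand{\Thalg}{\mathrm{Th}^{alg}}

\begin{document}
\title{A Decidable Algebraic Field\\ that Defines its Ring of Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Galois extension of $\Q$ which has finite local degree at every prime, has the Northcott property and defines its ring of integers, but whose first-order theory is decidable. So neither a definable ring of integers nor the Northcott property forces undecidability. A variant of the construction realizes every Turing degree by the theory of such a field.
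\end{abstract}

A set of algebraic numbers has the {\em Northcott property} if it contains only finitely many elements of absolute Weil height below any given bound. If $K/\Q$ is Galois, all images of $K$ in $\Qb_p$ generate the same extension $K_p$ of $\Q_p$, and $[K_p:\Q_p]$ is the {\em local degree} of $K$ at $p$. The Northcott property and finiteness of the local degrees are two standard ways of saying that an infinite extension is close to a number field.

Both have been used to extend Julia Robinson's proof [R] that number fields are undecidable. That proof first defines the ring of integers $\cO_K$ in $K$, and then defines $\Z$ in $\cO_K$. Finiteness conditions on local degrees give the first step for many infinite extensions ([V], [Sh]). For totally real fields, Vidaux and Videla [VV] obtained the second step from the Northcott property. This leaves two questions which, as far as we know, have remained open. {\em Is an algebraic extension of $\Q$ that defines its ring of integers always undecidable? Is a ring of algebraic integers with the Northcott property always undecidable?} One field refutes both.

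\begin{theorem}\label{main}
There is a Galois extension $K$ of $\Q$ such that
\begin{itemize}
\item[(a)] $K$ has finite local degree at every prime,
\item[(b)] $K$ has the Northcott property,
\item[(c)] $\cO_K$ is definable in the field $K$ without parameters,
\item[(d)] $K$ and $\cO_K$ are decidable, even with constants for all their elements.
\end{itemize}
\end{theorem}

Constants refer to a fixed computable presentation of $\Qb$. By (d), neither $K$ nor $\cO_K$ interprets the ring $\Z$, with or without parameters.

Known results leave little room for strengthening the theorem. A Galois extension $K/\Q$ with finite local degrees defines $\cO_K$ (apply Lemma \ref{def} to $K(\sqrt{-1})$). It is therefore undecidable in each of the following cases:
\begin{itemize}
\item if the local degrees are uniformly bounded: by Chebotarev's theorem no large prime then divides the degree of a finite subextension, so $\Z$ is definable in $\cO_K$ ([MRS1], restated as Theorem 6.2 of [MRS2]);
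\item if $K$ is totally real and has the Northcott property ([VV]);
\item if $K/\Q$ is abelian ([MRS2]).
\end{itemize}
On the decidable side there are the ring of all algebraic integers [D] and relatives of it ([PS], [JR]), the fields of totally real and of totally $S$-adic numbers for finite $S$ ([FHV], [E], [Fe1]), and various pseudo algebraically closed (PAC) fields ([FJ], [K]). All these have places of infinite local degree above almost every prime. Ershov's `wonderful' fields (see [E]) are decidable and carry a $p$-adic valuation for each $p$, but they are transcendental over $\Q$. Fehm [Fe2] found a PAC field with the Northcott property, and Checcoli and Fehm [CF] constructed Galois extensions satisfying (a) and (b).

Our plan comes from Koenigsmann's answer [K] to a question of Abraham Robinson. He uses Moret-Bailly's local-global principle and Weissauer's theorem to make an algebraic field PAC and Hilbertian. Its theory then depends only on its {\em algebraic part} $\Thalg(K)$, the record of which rational polynomials have a root in $K$. Those fields do not define their rings of integers [DF]. We therefore replace `PAC and Hilbertian' by a property that can hold when all $p$-adic places have finite degree, and show that it again reduces the theory to the algebraic part. As in [K], the algebraic part can also be made to carry arbitrary information:

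\begin{theorem}\label{degrees}
For every set $A$ of positive integers there is a Galois extension of $\Q$ satisfying (a), (b) and (c) whose theory is Turing equivalent to $A$.
\end{theorem}

Our construction uses large symmetric groups as Galois groups, and it does not touch the following problem.

\begin{question}
Can the field in Theorem \ref{main} have a prosolvable Galois group over $\Q$?
\end{question}

Section 1 collects the results we quote and proves the reduction to the algebraic part. The Boolean algebra of local truth values used there goes back to Feferman and Vaught and, for rings of integers, to [D], [PS] and [E]. Theorem \ref{main} is proved in Section 2 and Theorem \ref{degrees} in Section 3.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Classical tools and a criterion for decidability}

A {\bf local formula} is a formula in the language of rings with a predicate $\cO$ for a valuation ring. Let $\HEN$ be the theory of henselian, non-trivially valued fields of characteristic $0$.

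\begin{fact}{\em (A consequence of [Fl], Proposition 4.3)}\label{open}\\
Let $\Lambda\models\HEN$, let $E$ be a subfield, and let $a\in\Lambda^n$ satisfy a local formula $\psi$ with parameters in $E$. If $V$ is the Zariski locus of $a$ over $E$, then $\psi$ holds on a neighbourhood of $a$ in $V(\Lambda)$.
\end{fact}

Indeed, after field quantifiers are eliminated, $\psi$ depends only on leading terms of finitely many polynomials over $E$. Each of these polynomials vanishes on $V$ or has constant leading term near $a$.

Let $T_\infty$ be the recursively axiomatized theory of henselian valued fields whose value group is a $\Z$-group and whose residue field is a pseudofinite field of characteristic $0$ containing $\Qb$. Call a finite extension of $\Q_p$ {\bf wide} if its residue degree is divisible by $p!$.

\begin{fact}{\em (Ax--Kochen, Ershov and Ax; see [AK], [Ps], [A], [C])}\label{AKE}
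\begin{itemize}
\item[(i)] If two models of $T_\infty$ share an algebraically closed subfield $E$ contained in both valuation rings, they are elementarily equivalent over $E$. In particular, taking $E=\Qb$, the theory $T_\infty$ is complete.
\item[(ii)] From a consequence $\theta$ of $T_\infty$ one can compute an $m$ such that $\theta$ holds in every wide extension of $\Q_p$ with $p>m$.
\item[(iii)] The valued fields $\Q_p$ are decidable, uniformly in $p$. Hence so are the completions of explicitly given Galois number fields.
\end{itemize}
\end{fact}

In (i), elimination of field quantifiers reduces the claim to the residue fields, where it is Ax's theorem. For (ii), find a proof of $\theta$ and inspect the axioms it uses, with Weil's bound for those asserting points on curves.

By (i) and compactness, every local formula $\psi(x)$ has a quantifier-free counterpart $\psi^\infty(x)$ in the language of rings such that
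$$\Lambda\models\psi(a)\iff E\models\psi^\infty(a)$$
whenever $\Lambda\models T_\infty$, $E\subseteq\cO$ is an algebraically closed subfield, and $a$ is a tuple from $E$. We can compute such a $\psi^\infty$ by searching for a proof of this equivalence. If $\psi$ has parameters, we treat them as further variables in forming $\psi^\infty$.

\begin{fact}{\em (A special case of [MB], Th\'eor\`eme 1.3)}\label{MB}\\
Let $k/\Q$ be a finite Galois extension, $S$ a non-empty finite set of primes, and $V$ a smooth, geometrically irreducible curve, closed in an affine space over $k$. For $p\in S$ let $L_p/\Q_p$ be a finite Galois extension containing the images of $k$. For each embedding $\iota:k\to L_p$ let $\Omega_\iota\subseteq V^\iota(L_p)$ be non-empty and open, with $\tau\Omega_\iota=\Omega_{\tau\iota}$ for all $\tau\in\Gal(L_p/\Q_p)$.

Call $P\in V(\Qb)$ {\bf good} if its coordinates are integral over $\Z[1/S]$ and $\iota(P)\in\Omega_{\iota|k}$ for all $p\in S$ and all embeddings $\iota:\Qb\to\Qb_p$. If $V$ has a point with coordinates integral over $\Z[1/S]$, then it has infinitely many good points.
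\end{fact}

Moret-Bailly's theorem applies because no condition is imposed at the archimedean places. It yields one good point, and further ones after the points already found are removed from the $\Omega_\iota$.

For a field $M$ and $a,b\in M^\times$, put
$$S_{a,b}(M)=\{2x_1\mid x_1,\dots,x_4\in M,\ x_1^2-ax_2^2-bx_3^2+abx_4^2=1\}.$$

\begin{fact}{\em ([Pk], Proposition 2.3, extending [Po])}\label{Park}\\
If $k$ is a totally imaginary number field and $a,b\in k^\times$, then $\cO_k\subseteq S_{a,b}(k)+S_{a,b}(k)$.
\end{fact}

The next lemma is Poonen's argument [Po]; compare also [Sh].

\begin{lemma}\label{def}
If $K/\Q$ is Galois with finite local degrees and $\sqrt{-1}\in K$, then
$$\cO_K=\bigcap_{a,b\in K^\times}\bigl(S_{a,b}(K)+S_{a,b}(K)\bigr).$$
\end{lemma}
{\em Proof:} The inclusion $\subseteq$ follows from Fact \ref{Park}. Let $v$ be a finite place of $K$. The completion $K_v$ is a local field in which $K$ is dense, so the quaternion algebra $(a,b)$ is a division algebra over $K_v$ for some $a,b\in K^\times$. Its elements of norm $1$ are integral, so $S_{a,b}(K)$ lies in the valuation ring of $v$. \qed
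\medskip

We now describe our substitute for `PAC and Hilbertian'. A {\bf problem} over a field $M$ of characteristic $0$ consists of the following data.
\begin{itemize}
\item[(P1)] An absolutely irreducible $f\in M[T,X]$, monic in $X$.
\item[(P2)] Polynomials $g_1,\dots,g_s\in M[T,X,Y]$ ($s\geq0$), monic in $Y$, whose norms from $M[T,X,Y]/(f)$ to $M[T,Y]$ are irreducible.
\item[(P3)] A local formula $\varphi(T,X)$ with parameters in $M$ such that $\varphi^\infty$ holds at all but finitely many zeros of $f$ over $\overline M$.
\end{itemize}
By (P2), each $g_j$ is irreducible over the function field of the curve $f=0$. For bounded degrees and a fixed formula, (P1)--(P3) are first-order conditions on the coefficients and parameters, and they can be written down effectively. Let $\varphi^\circ$ be the local sentence saying that
$$\{t\mid\exists x\,(f(t,x)=0\wedge\varphi(t,x))\}$$
has non-empty interior.

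Let $K/\Q$ be Galois with $K_p$ wide for every $p$, and let $\Pi$ be its set of finite places. For a local formula $\psi$ and a tuple $a$ from $K$ put
$$\bv{\psi(a)}=\{v\in\Pi\mid K_v\models\psi(a)\}.$$
We call such a field $K$ {\bf rich} if every problem over $K$ with $\bv{\varphi^\circ}=\Pi$ has a {\bf solution}. By this we mean a zero $(t,x)\in K^2$ of $f$ such that $\bv{\varphi(t,x)}=\Pi$ and all $g_j(t,x,Y)$ are irreducible over $K$.

The following is the analogue of the decidability criterion for Hilbertian PAC fields in [K].

\begin{proposition}\label{crit}
Let $K$ be rich. Suppose that with an oracle $A$ one can decide $\Thalg(K)$ and compute, for each $p$, a Galois number field whose completion at $p$ is $K_p$. Then the theory of $(K,\cO_K)$, with constants for all elements of $K$, is decidable relative to $A$.
\end{proposition}
{\em Proof:} Since $K$ is normal, membership in $K\subseteq\Qb$ is decidable relative to $A$. Let $B$ be the Boolean algebra of all sets $\bv{\psi(a)}$, and let $I$ be the ideal of those lying above finitely many primes.

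Given a tuple $a$ from $K$, write $a=r(\xi)$, where $\xi$ generates $\Q(a)$ and $r$ is a tuple of rational polynomials. Let $\mu$ be the minimal polynomial of $\xi$. The images of $\xi$ under the embeddings $K\to K_p$ are exactly the roots of $\mu$ in $K_p$. Now $T_\infty$ proves that $\psi(r(x))\leftrightarrow\psi^\infty(r(x))$ for all roots $x$ of $\mu$. So Fact \ref{AKE}(ii) gives
\begin{equation}\label{inf}
\bv{\psi(a)}\notin I\iff\psi^\infty(a)\iff\bv{\neg\psi(a)}\in I.
\end{equation}
In particular $I$ is a maximal ideal.

Moreover, $\bv{\psi(a)}=\emptyset$ if and only if $\neg\exists x\,(\mu(x)=0\wedge\psi(r(x)))$ holds in every $K_p$. This is decidable relative to $A$. Indeed, $T_\infty$ proves the sentence or its negation, Fact \ref{AKE}(ii) settles all $p>m$, and Fact \ref{AKE}(iii) settles the other primes.

Finally, $B$ is atomless. A non-empty set $\bv{\psi(a)}$ contains all places above some place of $\Q(a)$. There are infinitely many of these, because $K/\Q$ is infinite and has finite local degrees. Any two are separated by a set $\bv{c\in\cO}$.

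\smallskip
{\em The axioms.} Consider the two-sorted structure $(K,B)$ with the ring operations, constants for $K$, the Boolean operations, a predicate for $I$, and the functions $a\mapsto\bv{\psi(a)}$. It defines $\cO_K$. Let $\Sigma$ consist of the following axioms.
\begin{itemize}
\item[(A1)] The first sort is a field extending $K$, and rational polynomials without a root in $K$ have no root in it.
\item[(A2)] The second sort is an atomless Boolean algebra with maximal ideal $I$.
\item[(A3)] The brackets commute with Boolean connectives and with substitution of ring terms. If $\HEN\vdash\forall x\,\psi(x)$, then $\bv{\psi(x)}=1$ for all $x$. If $x\neq y$, then $\bv{x=y}=0$.
\item[(A4)] For all $x$, $\bv{\psi(x)}\notin I$ if and only if $\psi^\infty(x)$.
\item[(A5)] For each tuple $a$ from $K$, whichever of $\bv{\psi(a)}=0$ and $\bv{\psi(a)}\neq0$ is true in $(K,B)$.
\item[(A6)] Let $f,g_1,\dots,g_s,\varphi_0$ be a problem, and let $\varphi_1,\dots,\varphi_r$ be further local formulas with parameters. Let $U_0,\dots,U_r$ be a partition of $1$ with $U_0\notin I$ and $U_l\leq\bv{\varphi_l^\circ}$ for all $l$. Then $f$ has a zero $(t,x)$ such that $U_l\leq\bv{\varphi_l(t,x)}$ for all $l$ and all $g_j(t,x,Y)$ are irreducible.
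\end{itemize}
The set $\Sigma$ is recursively enumerable relative to $A$, and $(K,B)$ satisfies (A1)--(A5). To check (A6), write $U_l=\bv{\vartheta_l}$ for local sentences $\vartheta_l$ with parameters, and put $\varphi=\bigvee_l(\vartheta_l\wedge\varphi_l)$. Then $\bv{\varphi^\circ}=\Pi$. By (\ref{inf}), $\vartheta_l^\infty$ holds only for $l=0$, so $\varphi^\infty$ and $\varphi_0^\infty$ agree at algebraic points. Hence richness applies to $\varphi$ and gives the required zero.

It remains to prove that $\Sigma$ is complete.

\smallskip
{\em Back and forth.} Let $(M_1,B_1)$ and $(M_2,B_2)$ be $\aleph_1$-saturated models of $\Sigma$. By (A3) and compactness, each ultrafilter $u$ of $B_i$ gives a model $\Lambda_u\supseteq M_i$ of $\HEN$ such that
$$\Lambda_u\models\psi(c)\iff\bv{\psi(c)}\in u$$
for all tuples $c$ from $M_i$. So relations between Boolean values can be checked in the fields $\Lambda_u$.

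A {\em match} is a pair $(\alpha,\beta)$ of the following kind. The map $\alpha:E_1\to E_2$ is a $K$-isomorphism between countable, relatively algebraically closed subfields of $M_1$ and $M_2$. The map $\beta:C_1\to C_2$ is an isomorphism between countable subalgebras of $B_1$ and $B_2$ which preserves $I$. For all $\psi$ and all tuples $c$ from $E_1$ we require
$$\bv{\psi(c)}\in C_1\quad\mbox{and}\quad\beta\bv{\psi(c)}=\bv{\psi(\alpha c)}.$$
By (A1) and (A3)--(A5), the identity of $K$ is part of a match. By symmetry it suffices to extend a given match to any element of $B_1$ or $M_1$.

First, $\beta$ extends to any countable subalgebra of $B_1$ containing $C_1$. For if an element is split into two non-zero parts, then both parts lie in $I$ if the element does, and otherwise exactly one does. By (A2), every such splitting can be copied in $B_2$, and saturation gives the extension.

Now let $a\in M_1\setminus E_1$, so $a$ is transcendental over $E_1$. Let $E'$ be the relative algebraic closure of $E_1(a)$ in $M_1$. Extend $\beta$ so that its domain contains all $\bv{\psi(c)}$ with $c$ from $E'$. We need a map $\gamma:E'\to M_2$ extending $\alpha$ such that
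\begin{itemize}
\item $\bv{\psi(\gamma c)}=\beta\bv{\psi(c)}$ for all $\psi$ and all tuples $c$ from $E'$, and
\item $\gamma$ sends monic irreducible polynomials over $E'$ to irreducible polynomials over $M_2$.
\end{itemize}
The first condition makes $\gamma$ a field embedding, and the second makes its image relatively algebraically closed. By saturation it is enough to satisfy finitely many of these conditions. Identify $E_1$ and $E_2$ with one field $E$. We are then given a tuple $c$ from $E'$, finitely many formulas $\psi_i(c)$ with parameters in $E$, and monic irreducible $P_1,\dots,P_s\in E'[Y]$ with coefficients among $c$.

Choose $x\in E'$, integral over $E[a]$, with $c$ in $E(a,x)$. Let $f(a,X)$ be its minimal polynomial. Then $f$ satisfies (P1), because $E$ is algebraically closed in $M_1$. Write $c=q(a,x)/d(a)$ with a tuple $q$ from $E[T,X]$ and $0\neq d\in E[T]$.

Let $y_j$ be a root of $P_j$, and choose $\nu_j\in\Z$ such that $y_j+\nu_jx$ generates $E(a,x,y_j)$ over $E(a)$. Put
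$$g_j(T,X,Y)=d(T)^{\deg P_j}\,P_j\bigl(Y/d(T)-\nu_jX\bigr),$$
where the non-leading coefficients of $P_j$ are replaced by the corresponding entries of $q/d$. This is a polynomial, monic in $Y$. Its norm is the minimal polynomial of $d(a)(y_j+\nu_jx)$ over $E(a)$, with $T$ in place of $a$. The norm is thus irreducible over $E$, and also over the regular extension $M_2$. So (P2) holds over $M_2$.

Let $U_0,\dots,U_r$ be the atoms of the algebra generated by the $\bv{\psi_i(c)}$, numbered so that $U_0\notin I$. Each $U_l$ is the value of a conjunction of the $\psi_i(c)$ and their negations. Let $\varphi_l(T,X)$ say that $d(T)\neq0$ and that this conjunction holds for $q(T,X)/d(T)$. Then $U_l=\bv{\varphi_l(a,x)}$.

By (A4), $\varphi_0^\infty$ holds at the generic point $(a,x)$ of the curve $f=0$, so (P3) holds for $\varphi_0$. Next let $u$ be an ultrafilter containing $U_l$. In $\Lambda_u$, the transcendental element $a$ satisfies $\exists X\,(f(T,X)=0\wedge\varphi_l(T,X))$. By Fact \ref{open}, $\varphi_l^\circ$ holds in $\Lambda_u$. Hence $U_l\leq\bv{\varphi_l^\circ}$ in $B_1$. The parameters of $\varphi_l^\circ$ lie in $E$, so $\beta U_l\leq\bv{\varphi_l^\circ}$ in $B_2$.

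Now (A6) gives a zero $(t,x')\in M_2^2$ of $f$ with $\beta U_l\leq\bv{\varphi_l(t,x')}$ for all $l$, and with all $g_j(t,x',Y)$ irreducible. In particular $d(t)\neq0$. Put $c'=q(t,x')/d(t)$. As the $\beta U_l$ form a partition, $\bv{\psi_i(c')}=\beta\bv{\psi_i(c)}$ for all $i$. The polynomial obtained from $P_j$ by substituting $c'$ for $c$ differs from $g_j(t,x',Y)$ by a scalar and an affine change of variable, so it is irreducible. This completes the back-and-forth argument. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{main}}

We shall build a rich field by solving one problem at a time. The first lemma adds irreducibility to Fact \ref{MB}. It also gives a degree bound that does not depend on the field to be avoided, which is what yields the Northcott property. Its proof combines linear systems with fixed boundary values, as in [MB], with the monodromy argument of [H].

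\begin{lemma}\label{bounded}
Assume the hypotheses of Fact \ref{MB}, and let $g_1,\dots,g_s\in k[V][Y]$ be monic and irreducible over $k(V)$. Then there is a $\Delta$ such that, for every number field $F\supseteq k$, there is a good point $P$ with the following property. The normal closure $N$ of $k(P)/\Q$ satisfies
$$N\neq k,\qquad[N:\Q]\leq\Delta,\qquad N\cap F=k,$$
and all $g_j(P,Y)$ are irreducible over $N$. In addition, we can require all elements of $N\setminus k$ to have height above any given bound.
\end{lemma}
{\em Proof:} The last assertion follows from the others. By Northcott's theorem only finitely many algebraic numbers have degree at most $\Delta$ and height at most the given bound, and we may adjoin them to $F$.

Let $C\supseteq V$ be the smooth projective model, $\gamma$ its genus, and $Z=C\setminus V$ the reduced boundary divisor, which is non-zero. Conjugates over $k$ of good points are good. So Fact \ref{MB} gives a reduced effective divisor $D$ over $k$, consisting of good points, of degree
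$$n\geq2\gamma+\deg Z+4.$$
Put $H=H^0(C,\cO_C(D-Z))\subseteq k(C)$. For $u\in H$ the function $1+u$ equals $1$ on $Z$, so
$$D_u=D+\mathrm{div}(1+u)$$
is an effective divisor of degree $n$ on $V$.

\smallskip
{\em Step 1. There is a full lattice in the $\Q$-vector space $H$ on which all points of $D_u$ are good.}

Fix a $\Q$-basis $u_1,\dots,u_e$ of $H$. For some finite set of primes $S'\supseteq S$, everything spreads out over $\cO_k[1/S']$ as follows. The curve $C$ has a smooth projective model in which $Z$ is disjoint from $D$, the complement of $Z$ is the closure of $V$ in its affine space, and the $u_i$ are regular outside $D$ and vanish along $Z$.

Let $p\notin S'$ and $u\in\sum\Z u_i$. A $\Qb_p$-point of $V$ with a non-integral coordinate reduces into $Z$. It is therefore not in $D$, and $1+u$ takes a unit value at it. So it is not in $D_u$.

Now let $p\in S'$ and fix $\iota:k\to\Qb_p$. The points of $D^\iota$ are distinct. By the implicit function theorem, if $u$ is $p$-adically small, each point of $D_u^\iota$ is close to a point of $D^\iota$ and is rational over the same local field. Membership in $\Omega_\iota$ and integrality are open conditions. Hence the lattice $b\sum\Z u_i$ works when the integer $b$ is sufficiently divisible by the primes in $S'$.

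\smallskip
{\em Step 2. Regard $H$ as an affine space over $k$, and put
$$\cY=\{(u,P_1,\dots,P_n)\mid D_u=P_1+\dots+P_n,\ \mbox{the }P_i\mbox{ distinct}\}.$$
Then $\cY$ is geometrically irreducible, and $P_1$ makes $k(\cY)$ a regular extension of $k(V)$.}

The variety $\cY$ is an $S_n$-torsor over a non-empty open subset of $H$. By Riemann--Roch no point lies on all $D_u$, so every geometric component of $\cY$ dominates $V$ through $P_1$. It therefore suffices to show that the fibre over a geometric generic point $\eta$ of $V$ is irreducible.

Work over an algebraic closure of $k(V)$. The functions $1+u$ that vanish at $\eta$ form a non-empty affine space $\cA$ of sections of $\cL=\cO_C(D-\eta)$. It is a coset of $H^0(\cL(-Z))$, and none of its members has a zero on $Z$. We have $\deg\cL(-Z)\geq2\gamma+3$. By Riemann--Roch, the restriction of $\cA$ to any effective divisor of degree at most $4$ on $V$ is surjective.

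Consequently the triples $(\sigma,P,P')$, where $P\neq P'$ are zeros of $\sigma\in\cA$, form an affine bundle over the complement of the diagonal in $V\times V$. This variety is irreducible, so the monodromy group of the $n-1$ zeros is doubly transitive.

Likewise, the sections with a multiple zero have codimension exactly $1$ in $\cA$. Those with a triple zero or with two multiple zeros have codimension at least $2$. So some section has one double zero and all other zeros simple. The incidence variety $\{(\sigma,P)\mid\sigma(P)=0\}$ is smooth, being an affine bundle over $V$. Hence the local monodromy at this section contains a transposition.

The monodromy group is therefore $S_{n-1}$. This says that the variety of sections in $\cA$ with an ordering of their distinct zeros is irreducible. The fibre of $\cY$ over $\eta$ is a non-empty open subset of that variety.

\smallskip
{\em Step 3. Specialization.}

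Let $R$ be the Weil restriction of $H$ to $\Q$. It is an affine space with $R(\Q)=H$ and $R_k=\prod_\tau H^\tau$, where $\tau$ runs through $\Gal(k/\Q)$. Put $\cY'=\prod_\tau\cY^\tau$. By Step 2, $k(\cY')$ is regular over $k$ and over $k(V)$. So $\cY'\times_kF$ is integral, and each $g_j$ defines an integral finite cover of $\cY'$.

View these as varieties over $\Q$, with dominant and generically finite maps to $R$. By Hilbert's irreducibility theorem for integer points ([Se], Chapter 3), there is a $u$ in the lattice of Step 1 over which all their fibres are spectra of fields of full degree.

The fibre of $\cY'$ is then the spectrum of the field $N$ generated over $k$ by the points of all conjugates of $D_u$, and $[N:k]=(n!)^{[k:\Q]}$. The divisor $D_u$ is irreducible over $k$, so $N$ is the normal closure of $k(P)/\Q$ for the good point $P=P_1$. The other fibres show that $N\otimes_kF$ is a field and that the $g_j(P,Y)$ are irreducible over $N$. We may take $\Delta=[k:\Q]\,(n!)^{[k:\Q]}$. \qed
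\medskip

The second lemma shows that, at large primes, a local formula can be enforced by integrality and by splitting a single polynomial.

\begin{lemma}\label{large}
Let $f$ and $\varphi$ satisfy (P1) and (P3) over a number field $k_0$. One can compute an integer $m$, a polynomial $h\in k_0[T,X]$ not divisible by $f$, and a polynomial $G\in k_0[T,X,Y]$ monic in $Y$, with the following properties.
\begin{itemize}
\item[(i)] The curve $V=\{(t,x,w)\mid f(t,x)=0,\ h(t,x)w=1\}$ is smooth and has a point with coordinates integral over $\Z[1/m!]$.
\item[(ii)] Let $p>m$, let $L$ be a wide extension of $\Q_p$, and let $\iota:k_0\to L$ be an embedding. If $(t,x,w)\in V^\iota(L)$ has integral coordinates and $G^\iota(t,x,Y)$ splits in $L$, then $L\models\varphi^\iota(t,x)$.
\end{itemize}
\end{lemma}
{\em Proof:} Add to $T_\infty$ the diagram of $k_0$, two constants $t,x$, and axioms saying that
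\begin{itemize}
\item $f(t,x)=0$,
\item $h(t,x)$ is a unit of $\cO$ for every $h\in k_0[T,X]$ not divisible by $f$,
\item $G(t,x,Y)$ splits for every $G\in k_0[T,X,Y]$ monic in $Y$.
\end{itemize}
In a model of this theory, $(t,x)$ is a generic zero of $f$, and the valuation ring contains an algebraic closure of $k_0(t,x)$. By (P3), $\varphi^\infty(t,x)$ holds, and hence so does $\varphi(t,x)$.

Search for a proof of $\varphi(t,x)$ from these axioms. Let $G$ be the product of the polynomials required to split in that proof. Let $h$ be the product of $\partial f/\partial X$ and the polynomials required to take unit values. Then $V$ is smooth.

Choose $m$ so large that the axioms of $T_\infty$ used in the proof hold in all wide extensions of $\Q_p$ for $p>m$ (Fact \ref{AKE}(ii)). Enlarge it so that the coefficients of these factors of $h$, and the coordinates of one point of $V(\Qb)$, are integral over $\Z[1/m!]$. In the situation of (ii) all these factors take integral values and their product is a unit, so each is a unit. Thus all axioms used in the proof hold in $L$. \qed
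\medskip

{\bf The construction.} Fix a computable list of $\Qb$. Also fix a computable list of all tuples $(f,g_1,\dots,g_s,\varphi)$ over $\Qb$ which satisfy (P1) and (P3) and in which the $g_j$ are monic in $Y$. Let each tuple occur infinitely often. Attach to it the data $m,h,G,V$ of Lemma \ref{large}, taking for $k_0$ the field generated by its coefficients and parameters.

At each moment we have Galois number fields $k\subseteq F$, a finite set $S$ of primes, and for each $p\in S$ a wide Galois extension $L_p/\Q_p$ containing the images of $k$. The field $k$ will grow to $K$. The field $F$ plays two roles: $K$ will meet it only in $k$, and the fields $L_p$ chosen later will contain its images. We start with $k=F=\Q(\sqrt{-1})$ and $S=\emptyset$.

At stage $i=1,2,\dots$ we call a Galois number field $N\supseteq k$ {\bf permitted} if
\begin{itemize}
\item $N\cap F=k$,
\item the images of $N$ in $\Qb_p$ lie in $L_p$ for all $p\in S$,
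\item all elements of $N\setminus k$ have multiplicative height greater than $i$.
\end{itemize}
To {\bf adjoin} $N$ is to replace $(k,F)$ by $(N,FN)$. Lemma \ref{bounded} produces permitted fields: the second condition holds there because $P$ is good. Stage $i$ has three steps.

\smallskip
(1) Let $p$ be the $i$-th prime. Let $L_p$ be the completion at $p$ of $F(\zeta)$, where $\zeta$ is a root of unity of order $p^{p!}-1$, and add $p$ to $S$. Find a permitted $N$ whose completion at $p$ is $L_p$, and adjoin it.

Such an $N$ exists by Lemma \ref{bounded} for the affine line. For each $\ell\in S$, take the sets $\Omega_\iota$ to be the open set of primitive elements of $L_\ell/\Q_\ell$.

\smallskip
(2) Test whether the $i$-th tuple on our list is a problem over $k$, whether $S$ contains all primes up to its $m$, and whether $(\varphi^\circ)^\iota$ holds in $L_p$ for all $p\in S$ and all $\iota:k\to L_p$. If one of the tests fails, go to (3). Otherwise find $P=(t,x,w)\in V(\Qb)$, with coordinates integral over $\Z[1/S]$, such that
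\begin{itemize}
\item the normal closure $N$ of $k(P)/\Q$ is permitted,
\item $L_p\models\varphi^\iota(\iota t,\iota x)$ for all $p\in S$ and all $\iota:N\to L_p$,
\item all $g_j(t,x,Y)$ are irreducible over $N$.
\end{itemize}
Adjoin $N$. Then enlarge $F$ to a Galois number field that splits $G(t,x,Y)$ and all $g_j(t,x,Y)$.

To see that $P$ exists, let $\Omega_\iota$ be the interior of the subset of $V^\iota(L_p)$ defined by $\varphi^\iota$. These sets are compatible with $\Gal(L_p/\Q_p)$. A non-empty open subset of $L_p$ contains a transcendental number, so $(\varphi^\circ)^\iota$ provides a generic zero of $f^\iota$ satisfying $\varphi^\iota$. By Fact \ref{open}, $\Omega_\iota$ is non-empty. Lemma \ref{large}(i) supplies the remaining hypothesis of Lemma \ref{bounded}, which gives $P$.

\smallskip
(3) Enlarge $F$ to a Galois number field containing the $i$-th algebraic number.

\smallskip
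All tests and requirements above are decidable. Those concerning the $L_p$ are sentences about the roots of given rational polynomials in $L_p$, so Fact \ref{AKE}(iii) applies. The height condition concerns a finite, computable list of algebraic numbers. We always take the first suitable object in a fixed enumeration, so the construction is effective. Let $K$ be the union of the fields $k$.

\medskip
{\bf Verification.} The extension $K/\Q$ is Galois and contains $\sqrt{-1}$. By step (1) and the definition of permitted fields, $K_p=L_p$ for all $p$. This gives (a), and Lemma \ref{def} gives (c). Elements of $K$ of height at most $i$ already lie in the number field with which stage $i$ begins. This gives (b).

The fields $F$ increase, and each adjoined $N$ meets the current $F$ in the current $k$. By induction,
\begin{equation}\label{meet}
K\cap F=k
\end{equation}
for every pair $(k,F)$ that occurs. By step (3), every algebraic number eventually lies in $F$. So membership in $K$, and hence $\Thalg(K)$, is decidable.

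Next we show that $K$ is rich. Take a problem over $K$ with $\bv{\varphi^\circ}=\Pi$. When it is considered at a sufficiently late stage, it passes all tests in step (2), since every embedding $k\to L_p$ extends to $K$. Let $(t,x,w)$ be the point chosen then, and let $S$ be the set of primes at that time.

At places above $S$, the formula $\varphi(t,x)$ holds by construction. If $p\notin S$, then $p>m$, and $L_p$ was chosen after $F$ had been made to split $G(t,x,Y)$. So Lemma \ref{large}(ii) shows that $\varphi(t,x)$ holds at all places above $p$. Thus $\bv{\varphi(t,x)}=\Pi$.

Finally, at the end of that step each $g_j(t,x,Y)$ is irreducible over $k$ and splits in $F$. By (\ref{meet}), the Galois extensions $K$ and $F$ of $k$ are linearly disjoint. So $g_j(t,x,Y)$ stays irreducible over $K$, and $(t,x)$ is a solution.

Proposition \ref{crit}, with the empty oracle, now gives (d). \qed

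%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{degrees}}

Run the construction of Section 2 with one further step at each stage $i$.

\smallskip
(4) Find the first permitted field $N_i\neq k$. It exists by Lemma \ref{bounded} for the affine line. If $i\in A$, adjoin $N_i$. If $i\notin A$, keep $k$ and replace $F$ by $FN_i$.

\smallskip
Let $K_A$ be the resulting field. The verification in Section 2 applies unchanged, so $K_A$ is rich and satisfies (a), (b) and (c). The construction is effective relative to $A$. By Proposition \ref{crit}, the theory of $K_A$ is computable from $A$.

Conversely, (\ref{meet}) shows that $N_i\subseteq K_A$ if and only if $i\in A$. The field $N_i$ can be computed from $A\cap\{1,\dots,i-1\}$, and $\Thalg(K_A)$ tells us whether it lies in $K_A$. So $A$ can be recovered, one integer at a time, from the theory of $K_A$. \qed

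\end{document}
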